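\documentclass[11pt]{article}
\usepackage[margin=2.7cm]{geometry}
\usepackage{amsmath,amssymb,amsthm}
\usepackage[hidelinks]{hyperref}

\newtheorem{theorem}{Theorem}[section]
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{fact}[theorem]{Fact}
\newtheorem{observation}[theorem]{Observation}
\newtheorem{question}[theorem]{Question}
\theoremstyle{definition}
\newtheorem{definition}[theorem]{Definition}
\theoremstyle{remark}
\newtheorem{claim}[theorem]{Claim}

\DeclareMathOperator{\CS}{CS}
\DeclareMathOperator{\TCS}{TCS}
\DeclareMathOperator{\VS}{VS}
\DeclareMathOperator{\D}{D}
\DeclareMathOperator{\Ts}{Ts}
\DeclareMathOperator{\etd}{etd}
\DeclareMathOperator{\dom}{dom}
\DeclareMathOperator{\core}{core}
\newcommand{\cC}{\mathcal{C}}
\newcommand{\cL}{\mathcal{L}}

\title{Separating Clause Space from Variable Space\\ in Resolution}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}
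\maketitle

\begin{abstract}
The memory used by a resolution refutation can be measured by the number of clauses, or by the number of distinct variables, that it holds at one time. The known methods for bounding clause space from below, via width and via pebbling, stop at the variable space of the formula. We show that clause space can be exponentially larger: there are $4$-CNF formulas of variable space $O(w)$ and clause space $2^{\Omega(w)}$. This is optimal up to the constant in the exponent.

Our examples are Tseitin formulas on $w\times\ell$ grids. For $2w\le\ell\le 2^{2^{w^{1/3}}}$, we determine their clause space to be $\Theta(w\log(\ell/w))$, where the previous lower bound was $\Omega(w)$. We also determine, up to a constant factor, the clause space of Tseitin formulas on all graphs of at least polylogarithmic edge connectivity. Finally, we prove a tight lifting theorem. If a formula has refutation depth $d$ and each variable is replaced by a parity of $w\ge C\log^2(2d)$ variables, then the resulting formula has clause space $\Theta(wd)$. All lower bounds hold for refutations of arbitrary length.
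\end{abstract}

\section{Introduction}

Esteban and Tor\'an~\cite{ET} and Alekhnovich, Ben-Sasson, Razborov, and Wigderson~\cite{ABRW} proved the first lower bounds on the number of clauses that a resolution refutation must keep in memory. Atserias and Dalmau~\cite{AD} explained these bounds by showing that this number is at least the refutation width minus the width of the formula. Nordstr\"om~\cite{Nor09} found formulas that need more memory than their width suggests. Ben-Sasson and Nordstr\"om~\cite{BN} then gave a general method for constructing such formulas, which turns a lower bound on the number of variables in memory into one on the number of clauses.

These results involve two measures of an unsatisfiable CNF formula $F$. Its \emph{clause space} $\CS(F)$ is the least $m$ such that $F$ can be refuted while storing at most $m$ clauses at a time. Its \emph{variable space} $\VS(F)$ is defined likewise, but counts the distinct variables in the stored clauses. Up to an additive constant, both are at most the \emph{depth} $\D(F)$, the number of queries needed to find a falsified clause. See \cite{Nor13} for a survey. We develop a lower bound method for clause space that passes variable space and reaches depth.

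\subsection{Variable Space: An Exponential Separation}

Refutation width is at most variable space. The theorem of \cite{BN} states that replacing every variable of $F$ by a parity of two variables yields a formula of clause space at least $\VS(F)$, and this formula has variable space at most $2\VS(F)$. Thus neither method can answer the following question, which to our knowledge has remained open.

\begin{question}\label{q:main}
Is $\CS(F)=O(\VS(F))$ for all unsatisfiable CNF formulas $F$? Is $\CS(F)$ at least bounded by a polynomial in $\VS(F)$?
\end{question}

There are $3^s$ clauses over $s$ variables, so $\CS(F)\le 3^{\VS(F)}$. Our first theorem shows that this trivial bound is tight up to the constant in the exponent. Both parts of Question~\ref{q:main} therefore have a negative answer.

\begin{theorem}\label{thm:separation}
For every $w\ge2$, there is an unsatisfiable $4$-CNF formula $F$ with $\VS(F)\le w+3$ and $\CS(F)\ge 2^{\Omega(w)}$.
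\end{theorem}

These formulas have size doubly exponential in $w$. Theorem~\ref{thm:grid} below also gives formulas of size $n$ and variable space $n^{\Theta(1)}$ for which $\CS(F)=\Omega(\VS(F)\log n)$.

\subsection{Tseitin Formulas: Closing the Logarithmic Gap}

The \emph{Tseitin formula} $\Ts(G)$ of a connected graph $G$ encodes a contradictory system of parity equations, with one variable per edge and one equation per vertex. Galesi, Talebanfard, and Tor\'an~\cite{GTT} characterised its width, variable space, and depth by cops-and-robber games and showed that these measures agree up to a logarithmic factor. Their characterisations leave such a factor undetermined for clause space. Tor\'an and W\"orz~\cite{TW} showed that the tree-like clause space of $\Ts(G)$ exceeds its clause space by at most a logarithmic factor, and that this factor is needed for some graphs.

The standard example of this gap is the grid $G_{w,\ell}$ with $w$ rows and $\ell$ columns. Grids of this shape underlie the length--space trade-offs of Beame, Beck, and Impagliazzo~\cite{BBI}. Sweeping from left to right refutes $\Ts(G_{w,\ell})$ in clause space $2^{O(w)}$, and repeated bisection does so in clause space $O(w\log(\ell/w))$. The known lower bound is $\Omega(w)$ \cite{ET,ABRW,AD}. We show that bisection is optimal.

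\begin{theorem}\label{thm:grid}
For $w\ge2$ and $2w\le\ell\le 2^{2^{w^{1/3}}}$, it holds that $\CS(\Ts(G_{w,\ell}))=\Theta(w\log(\ell/w))$.
\end{theorem}

For graphs without small cuts, we obtain a general characterisation. Write $\etd(G)$ for the treedepth of the line graph of $G$.

\begin{theorem}\label{thm:connected}
There is a constant $C$ such that every multigraph $G$ with $N\ge1$ edges and edge connectivity at least $C\log^2(2N)$ satisfies
\[
\etd(G)/6\le\CS(\Ts(G))\le\etd(G)+2.
\]
\end{theorem}

Some assumption on $G$ is necessary. A star with $N$ edges has $\etd(G)=N$, while its Tseitin formula has constant clause space.

\subsection{Parity Substitution: From Depth to Clause Space}

Let $F[\oplus_w]$ be obtained from $F$ by replacing each variable by the parity of $w$ new variables. For $w=2$, the clause space of this formula is at least the variable space of $F$ \cite{BN}. For moderately large $w$, we show that it is determined by the depth of $F$.

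\begin{theorem}\label{thm:lifting}
There is a constant $C$ such that, for every unsatisfiable CNF formula $F$ of depth $d\ge1$ and every $w\ge C\log^2(2d)$,
\[
wd/12\le\CS(F[\oplus_w])\le wd+2.
\]
\end{theorem}

For example, Chan~\cite{Chan} proved that the depth of the pebbling formula of a directed acyclic graph is its reversible pebbling price $r$. After substitution with $w\ge C\log^2(2r)$, the pebbling formula thus has clause space $\Theta(wr)$.

The bound on $w$ cannot be lowered to $o(\log d)$. Indeed, chains of implications have unbounded depth, but after substitution they have variable space at most $2w$ and hence clause space at most $3^{2w}$.

Razborov~\cite{Raz}, Tor\'an and W\"orz~\cite{TW}, and Papamakarios and Razborov~\cite{PR} bound depth or tree-like complexity in terms of the clause or variable space of a refutation. For general formulas, these bounds also depend on the length of the refutation. Razborov~\cite{Raz} moreover relates depth polynomially to total space, which counts all literal occurrences. In Theorems~\ref{thm:grid}--\ref{thm:lifting}, clause space, tree-like clause space, and depth agree up to a constant factor, with no assumption on length.

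\subsection{Analysing Refutations via Windows}

We start from an observation of \cite{ET,ABRW}: if an assignment satisfies $g$ clauses, then $g$ of its values suffice to do so. It is usually applied step by step, to maintain a small assignment that satisfies the current memory. Such an argument forgets old values, and so gains nothing from the earlier levels of a recursive refutation.

We instead construct a growing restriction together with a shrinking time interval, called a \emph{window}. Under the restriction, the memory contains only wide clauses at the start of the window and a falsified clause at its end. In each round, we consider the \emph{last} time at which $g$ further values suffice to satisfy all narrow clauses. We fix these values and wait for the \emph{first} new narrow clause. At every time in between, the values satisfy more than $g$ stored clauses, since otherwise the chosen time would not have been the last. We then falsify the new clause and continue in the smaller window. Satisfied clauses are never counted again, so the contributions of the rounds add up.

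Falsifying the new clause may narrow the clauses at the start of the window. Section~\ref{sec:windows} overcomes this by comparing logarithmically many width thresholds, which yields Theorems~\ref{thm:connected} and~\ref{thm:lifting}. In grids, the axioms themselves are narrow. Section~\ref{sec:grids} handles this case by discounting clauses that can be falsified only by confining the violated equation to a small part of the grid.

\section{Preliminaries}

Logarithms are to base $2$. Graphs have no loops but may have parallel edges.

\subsection{Resolution}

A \emph{clause} is a disjunction of literals over distinct variables. The clauses of a CNF formula $F$ are its \emph{axioms}. A \emph{refutation} of $F$ is a sequence $\cC_0,\dots,\cC_T$ of sets of clauses such that $\cC_0=\emptyset$, the set $\cC_T$ contains the empty clause, and each set arises from its predecessor by one of the following steps:
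\begin{enumerate}
\item adding an axiom,
\item adding the \emph{resolvent} $C\vee C'$ of two present clauses $C\vee x$ and $C'\vee\neg x$, or
\item removing a clause.
\end{enumerate}
Its \emph{clause space} is $\max_u|\cC_u|$, and its \emph{variable space} is the largest number of variables occurring in one $\cC_u$. Minimising over all refutations gives $\CS(F)$ and $\VS(F)$. We write $\TCS(F)$ for the least clause space of a tree-like refutation.

The \emph{depth} $\D(F)$ is the least depth of a decision tree that finds, for every assignment, an axiom falsified by the answers to its queries. It equals the least depth of a resolution refutation, see \cite{Urq}.

\begin{fact}[\cite{ET}]\label{fact:depth}
Every unsatisfiable CNF formula $F$ satisfies $\CS(F)\le\TCS(F)\le\D(F)+2$.
\end{fact}

A \emph{restriction} $\rho$ is a partial assignment. Its size $|\rho|$ is the size of its domain $\dom\rho$, and the variables outside $\dom\rho$ are \emph{free}. We write $\rho\sigma$ for the union of two compatible restrictions. A clause \emph{survives} $\rho$ if $\rho$ makes none of its literals true. It is \emph{falsified} by $\rho$ if $\rho$ makes all of its literals false.

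The formula $F[\oplus_w]$ has a \emph{block} of $w$ variables for each variable of $F$. For every axiom $A$ of $F$, and every assignment to the blocks of the variables of $A$ whose parities falsify $A$, it has the axiom excluding exactly that assignment.

\subsection{Tseitin Formulas}

Let $G$ be a connected graph and let $\chi\colon V(G)\to\{0,1\}$ have odd sum. We identify edges with variables. The formula $\Ts(G)$ encodes, for each vertex $v$, the equation $\sum_{e\ni v}e\equiv\chi(v)\pmod 2$, using one axiom for each violating assignment to the edges at $v$. Our results hold for every choice of $\chi$.

Let $A_v$ be the set of total assignments that violate the equation at $v$ and no other. For a restriction $\alpha$, define
\[
V(\alpha)=\{v\in V(G)\mid \alpha\text{ extends to an element of }A_v\}.
\]
Extending $\alpha$ can only shrink $V(\alpha)$. A set $I$ of free edges is \emph{independent under $\alpha$} if deleting $I$ does not increase the number of components of $G-\dom\alpha$.

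\begin{fact}\label{fact:parity}
Let $\alpha$ be a restriction.
\begin{enumerate}
\item[(a)] The set $V(\alpha)$ is empty or is the vertex set of a component of $G-\dom\alpha$. Moreover, $V(\emptyset)=V(G)$.
\item[(b)] If $v\in V(\alpha)$ and $I$ is independent under $\alpha$, then a uniformly random $x\in A_v$ extending $\alpha$ is uniformly distributed on $I$.
\end{enumerate}
\end{fact}

\begin{proof}
Flipping the edges of a path changes the status of the equations at its two ends and of no others. Every assignment violates an odd number of equations, so such flips produce an element of each $A_v$. They also show that $V(\alpha)$ is a union of components of $G-\dom\alpha$. Suppose that $x\in A_v$ and $x'\in A_{v'}$ extend $\alpha$, where $v\ne v'$. The edges on which they differ form a subgraph of $G-\dom\alpha$ whose vertices of odd degree are $v$ and $v'$. Hence $v$ and $v'$ lie in the same component.

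For (b), every $e\in I$ lies on a cycle of $G-\dom\alpha$ that avoids $I\setminus\{e\}$. Flipping this cycle preserves the distribution of $x$ and changes no edge of $I$ other than $e$.
\end{proof}

The independent sets form the cographic matroid of $G-\dom\alpha$. A \emph{basis} of a clause $C$ under $\alpha$ is a maximal independent set $Y$ of its free variables, and its \emph{rank} is $|Y|$. By maximality, all other free variables of $C$ are bridges of $G-\dom\alpha-Y$. Assigning a further edge contracts it in the matroid, so the rank of $C$ stays the same or drops by one.

\section{Windows}\label{sec:windows}

In this section, we prove Theorems~\ref{thm:connected} and~\ref{thm:lifting}. Fix a refutation $\cC_0,\dots,\cC_T$ of clause space $m\ge2$. Let $k=\lfloor\log m\rfloor+1$, so that $2^k>m$, and let $K\ge k$ be an integer.

\begin{definition}
An interval $[s,t]\subseteq[0,T]$ is a \emph{$(\rho,K)$-window} if every clause of $\cC_s$ that survives $\rho$ has more than $K$ free variables, and $\rho$ falsifies a clause of $\cC_t$.
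\end{definition}

For example, $[0,T]$ is an $(\emptyset,K)$-window. We shall extend $\rho$ by restrictions from a family of the following kind.

\begin{definition}
A non-empty family $\cL$ of restrictions of the variables free under $\rho$ is \emph{$(g,K)$-rich} if it is closed under taking subrestrictions and has the following property. Let $\sigma\in\cL$ with $|\sigma|\le g$, and consider at most $m$ clauses that survive $\rho\sigma$, each with more than $K$ free variables. Then some extension of $\sigma$ in $\cL$ satisfies all of them.
\end{definition}

\begin{lemma}[Window lemma]\label{lem:window}
Let $[s,t]$ be a $(\rho,K)$-window, let $g\ge2kK$, and let $\cL$ be $(g,K)$-rich. Then there are $\sigma\in\cL$, a restriction $\tau$ with $|\tau|\le g$, and a $(\rho\sigma\tau,2K)$-window $[a,b]\subseteq[s,t]$ such that, whenever $a<u<b$, more than $(|\sigma|+|\tau|)/3$ clauses of $\cC_u$ survive $\rho$ but not $\rho\sigma$.
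\end{lemma}

\begin{proof}
For $0\le i\le k$, call a time $u\in[s,t]$ \emph{$i$-good} if there is a $\sigma\in\cL$ with $|\sigma|\le2^ig$ such that every clause of $\cC_u$ surviving $\rho\sigma$ has more than $(2i+1)K$ free variables. Let $a_i$ be the last $i$-good time, or $-\infty$ if there is none. The time $s$ is $0$-good, and $t$ is not $i$-good for any $i$.

\begin{claim}\label{cl:level}
There is an $i\in\{1,\dots,k\}$ with $a_i\ge a_{i-1}$ and $a_i\ge s$.
\end{claim}

\begin{proof}[Proof of Claim]
By richness, a witness that $a_0$ is $0$-good extends to a member of $\cL$ satisfying all clauses of $\cC_{a_0}$ that survive $\rho$. Keeping one value for each of these clauses gives such a member of size at most $m\le2^kg$. Thus $a_0$ is $k$-good, and $a_k\ge a_0$. The least $i\ge1$ with $a_i\ge a_0$ satisfies $a_{i-1}\le a_0\le a_i$.
\end{proof}

Fix $i$ as in Claim~\ref{cl:level}, put $a=a_i$, and let $\sigma$ witness that $a$ is $i$-good. Let $b$ be the first time after $a$ at which some clause of $\cC_b$ survives $\rho\sigma$ with at most $(2i-1)K$ free variables. The time $t$ has this property, so $b\le t$. Let $\tau$ assign these variables so as to falsify the clause. Then $|\tau|\le(2i-1)K\le g$. Every clause of $\cC_a$ surviving $\rho\sigma\tau$ has more than $(2i+1)K-(2i-1)K=2K$ free variables. Hence $[a,b]$ is a $(\rho\sigma\tau,2K)$-window.

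Now let $a<u<b$, and suppose that exactly $p$ clauses of $\cC_u$ survive $\rho$ but not $\rho\sigma$. Keeping one satisfying value of $\sigma$ for each of them gives $\sigma'\in\cL$ with $|\sigma'|\le p$. The same clauses of $\cC_u$ survive $\rho\sigma'$ and $\rho\sigma$. Since $u<b$, each of them has more than $(2i-1)K$ free variables under $\rho\sigma$, and hence under $\rho\sigma'$. But $u>a_{i-1}$, so $u$ is not $(i-1)$-good. It follows that
\[
p>2^{i-1}g\ge\frac{2^ig+g}{3}\ge\frac{|\sigma|+|\tau|}{3}.\qedhere
\]
\end{proof}

We apply Lemma~\ref{lem:window} in \emph{rounds}. Each round starts from the interval $[a,b]$ produced by the previous round and from an extension of its restriction $\rho\sigma\tau$. A round is \emph{proper} if $b>a+1$.

\begin{observation}\label{obs:rounds}
The following assertions hold.
\begin{enumerate}
\item[(a)] A sequence of proper rounds has length at most $m$, and the sum of $|\sigma|+|\tau|$ over these rounds is at most $3m$.
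\item[(b)] If a round is not proper, then $\rho\sigma\tau$ falsifies an axiom.
\item[(c)] Let $\pi$ be a random assignment to a fixed set $Q$ of variables free under $\rho\sigma\tau$, such that any $k$ of them receive independent uniform values. Then $[a,b]$ is a $(\rho\sigma\tau\pi,K)$-window for some outcome $\pi$.
\end{enumerate}
\end{observation}

\begin{proof}
For (a), choose $u$ in the interior of the last window. It lies in the interior of all earlier windows. The subsets of $\cC_u$ that Lemma~\ref{lem:window} counts in the different rounds are non-empty and pairwise disjoint.

For (b), the falsified clause of $\cC_b=\cC_{a+1}$ is not in $\cC_a$. If it were a resolvent of two clauses of $\cC_a$, then one of these would survive with at most one free variable. So it is an axiom.

For (c), a clause with at least $k$ variables in $Q$ survives $\pi$ with probability at most $2^{-k}<1/m$. Hence some outcome satisfies all such clauses of $\cC_a$. Every other clause loses fewer than $k\le K$ free variables.
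\end{proof}

\subsection{Parity Substitution}

\begin{proof}[Proof of Theorem~\ref{thm:lifting}]
Querying whole blocks shows that $\D(F[\oplus_w])\le wd$. So $m=\CS(F[\oplus_w])$ is at most $wd+2$ by Fact~\ref{fact:depth}. For the lower bound, fix a refutation of clause space $m$, and put $K=30k$ and $g=\lfloor w/8\rfloor$. If $C$ is large enough, then $w\ge480k^2$ and hence $g\ge2kK$.

We maintain a restriction $\rho$ and a $(\rho,K)$-window. Each block is either \emph{closed} and fully assigned, or \emph{open} with at most $w/4$ assigned variables. The parities of the closed blocks form a restriction $\alpha$ of $F$, for which we maintain
\begin{equation}\label{eq:depth}
\D(F|_\alpha)\ge d-|\alpha|.
\end{equation}
Initially, $\rho$ is empty and the window is $[0,T]$. In each round, let $\cL$ consist of the restrictions of the free variables that assign at most $w/4$ variables of each block.

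\begin{claim}
The family $\cL$ is $(g,K)$-rich.
\end{claim}

\begin{proof}[Proof of Claim]
Closure under subrestrictions is clear. Let $\sigma\in\cL$ with $|\sigma|\le g$. Partition every block into $g$ groups of between $8$ and $15$ variables. Independently in each group, pick a uniformly random variable and, if it is free under $\rho\sigma$, give it a uniformly random value. The resulting extension of $\sigma$ assigns at most $2g\le w/4$ variables per block.

A clause with $j$ free variables in a group is satisfied by the choice in that group with probability at least $j/30$. A clause with more than $K$ free variables therefore survives with probability at most $e^{-K/30}<1/m$. The claim follows from a union bound.
\end{proof}

Apply Lemma~\ref{lem:window}. Under $\rho\sigma\tau$, each open block has at least $w-w/4-w/4-w/8>k$ free variables.

Suppose that the round is proper. We close all open blocks that now have more than $w/4$ assigned variables. Their parities can be chosen one at a time so that \eqref{eq:depth} is preserved, because every variable has a value that lowers the depth by at most one. Assign the free variables of these blocks uniformly at random subject to the chosen parities. Any $k$ of these variables are independent and uniform. By Observation~\ref{obs:rounds}(c), some outcome yields a window for the next round.

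By Observation~\ref{obs:rounds}(a), we eventually reach a round that is not proper. By part (b), its restriction $\rho\sigma\tau$ falsifies an axiom of $F[\oplus_w]$. All blocks of this axiom are fully assigned, so they were closed before this round. Hence $\alpha$ falsifies an axiom of $F$, and $|\alpha|\ge d$ by \eqref{eq:depth}. In every closed block, more than $w/4$ variables were assigned by the restrictions $\sigma$ and $\tau$ of proper rounds. Part (a) now gives $dw/4\le3m$.
\end{proof}

\subsection{Highly Connected Graphs}

For Theorem~\ref{thm:connected}, cuts take the place of blocks. We need the following bound on their number.

\begin{theorem}[Karger and Stein \cite{KS}]\label{thm:cuts}
Let $H$ be a $\mu$-edge-connected multigraph on $n$ vertices, where $\mu\ge1$. For every integer $i\ge1$, at most $n^{2i}$ cuts of $H$ have at most $i\mu$ edges.
\end{theorem}

We also use the recursive definition of treedepth, which reads as follows for line graphs. An edgeless graph $H$ has $\etd(H)=0$. A connected graph with an edge has $\etd(H)=1+\min_e\etd(H-e)$. For any other graph, $\etd(H)$ is the maximum over its components. In particular, deleting $j$ edges lowers $\etd$ by at most $j$.

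\begin{proof}[Proof of Theorem~\ref{thm:connected}]
A decision tree can follow this recursion, always continuing in a component whose restricted equations are contradictory. So $m=\CS(\Ts(G))$ is at most $\etd(G)+2\le N+2$.

For the lower bound, let $\lambda$ be the edge connectivity of $G$. Put $\mu=\lfloor\lambda/4\rfloor$, $g=\lfloor\mu/8\rfloor$, and $K=128(k+1)$. If $C$ is large enough, then
\[
g\ge2kK,\qquad \mu\ge64\log|V(G)|,\qquad \sum_{j\ge\mu}2^{-j/16}<\frac12.
\]
We maintain a $\mu$-edge-connected subgraph $H$, a restriction $\rho$, and a $(\rho,K)$-window. The restriction assigns exactly the edges outside $H$ and satisfies the equations of all vertices outside $H$. We start with $H=G$ and stop when $H$ is a single vertex. In each round, let $\cL$ consist of the restrictions of $E(H)$ that assign at most a quarter of the edges of every cut of $H$.

\begin{claim}
The family $\cL$ is $(g,K)$-rich.
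\end{claim}

\begin{proof}[Proof of Claim]
Closure under subrestrictions is clear. A restriction $\sigma$ with $|\sigma|\le g$ assigns at most an eighth of each cut. Select each remaining edge independently with probability $1/64$ and give it a uniformly random value.

In a cut with $j\ge\mu$ edges, more than $j/8$ edges are selected with probability at most $(e/8)^{j/8}\le2^{-j/8}$. By Theorem~\ref{thm:cuts}, there are at most $|V(G)|^{4j/\mu}\le2^{j/16}$ such cuts. So the extension lies in $\cL$ with probability greater than $1/2$. A clause with more than $K$ free variables survives with probability at most $e^{-K/128}<1/(2m)$. Some outcome is therefore as required.
\end{proof}

Apply Lemma~\ref{lem:window}. Every cut of $H_1=H-\dom(\sigma\tau)$ has at least $5\mu/8>k$ edges. In particular, each vertex of $H$ still has a free edge. So no axiom is falsified, and the round is proper by Observation~\ref{obs:rounds}(b).

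Starting from $H_1$, repeatedly delete a cut with fewer than $\mu$ edges from some component, for as long as this is possible. Let $H'$ be a resulting component that maximises $\etd$, and discard the others. Choose $v\in V(H')$ and a uniformly random $x\in A_v$ extending $\rho\sigma\tau$. Apply Fact~\ref{fact:parity} to the restricted equations on the connected graph $H_1$. It shows that such an $x$ exists and that any $k$ edges of $H_1$ receive independent uniform values. By Observation~\ref{obs:rounds}(c), for some $x$ we may take its restriction to the edges outside $H'$ as the new $\rho$, and continue with $H'$.

The process stops by Observation~\ref{obs:rounds}(a). Let $X$ be the set of edges assigned by the restrictions $\sigma$ and $\tau$ of all rounds, and let $Y$ be the set of edges in the deleted small cuts. Then $|X|\le3m$ and $\etd(G)\le|X|+|Y|$.

It remains to bound $|Y|$. The discarded components and the final vertex partition $V(G)$ into $r\ge2$ parts. Each deleted cut increased the number of parts, so $|Y|\le\mu(r-1)\le\lambda r/4$. At least $\lambda r/2$ edges of $G$ join different parts, and all of them lie in $X\cup Y$. Hence $|X|\ge\lambda r/4\ge|Y|$, and $\etd(G)\le2|X|\le6m$.
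\end{proof}

\section{Grids}\label{sec:grids}

Theorems~\ref{thm:separation} and~\ref{thm:grid} both follow from the next lemma.

\begin{lemma}\label{lem:grid}
There is a constant $c>0$ with the following property. Let $w\ge2$, $\ell\ge2w$, and $m=\CS(\Ts(G_{w,\ell}))$. If $\log m\le cw$, then
\[
m\ge\frac{c\,w\log(\ell/w)}{1+\sqrt{(\log m)^3/w}}.
\]
\end{lemma}

\begin{proof}[Proof of Theorem~\ref{thm:separation} (assuming Lemma~\ref{lem:grid})]
Let $\ell=w\cdot2^{2^w}$ and $F=\Ts(G_{w,\ell})$. This is a $4$-CNF formula. Either $\CS(F)>2^{cw}$, or the denominator in Lemma~\ref{lem:grid} is $O(w)$ and the lemma gives $\CS(F)=\Omega(2^w)$.

To bound the variable space, process the vertices column by column, from top to bottom. At most $w+1$ edges join processed to unprocessed vertices. Keep a set of clauses over these edges that implies the sum of the processed equations. The axioms of the next vertex mention at most two further edges. Since resolution is implicationally complete, the next such set can be derived using only these at most $w+3$ variables. The final sum is $0\equiv1$.
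\end{proof}

\begin{proof}[Proof of Theorem~\ref{thm:grid} (assuming Lemma~\ref{lem:grid})]
A decision tree can query the $w$ edges of a middle cut and continue in the contradictory half. Once at most $w$ columns remain, it halves rows and columns alternately, using $O(w)$ further queries. By Fact~\ref{fact:depth}, the clause space $m$ is $O(w\log(\ell/w))$. In the given range of $\ell$, this implies $\log m=O(w^{1/3})$. So for large $w$, Lemma~\ref{lem:grid} applies and its denominator is bounded. Only finitely many pairs $(w,\ell)$ remain.
\end{proof}

We turn to the proof of Lemma~\ref{lem:grid}. Write $G=G_{w,\ell}$ and fix a refutation $\cC_0,\dots,\cC_T$ of $\Ts(G)$ of clause space $m$, where $1\le\log m\le cw$. Set
\[
k=\lfloor\log m\rfloor+1,\qquad g=\lfloor w/64\rfloor,\qquad h=\big\lfloor\sqrt{g/(4k)}\big\rfloor,\qquad R=\lfloor h/16\rfloor.
\]
For sufficiently small $c$, we have $w>64$, $R\ge1$, and $R=\Theta(\sqrt{w/\log m})$.

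\subsection{Cores}

A \emph{box} is a subgraph of $G$ induced by at least $w$ consecutive columns. A vertex set or subgraph is \emph{tall} if it meets at least $w/4$ rows.

Draw $G$ on the integer lattice and divide the plane into half-open $h\times h$ squares. A \emph{tile} is the set of edges whose midpoints lie in one such square, so it has at most $2h^2$ edges. A \emph{transversal} is a set containing at most one edge from each tile. A set $Z$ of edges is \emph{sparse in} a box $B$ if $Z\cap E(B)$ is covered by $R$ transversals and $7g$ further edges.

Deleting a sparse set leaves one dominant piece of the box. We find it by the usual argument for tangles \cite{RS}, orienting each small cut towards its large side. Single vertices count as $2$-edge-connected.

\begin{lemma}\label{lem:core}
Let $Z$ be sparse in $B$. Then $B-Z$ has a tall $2$-edge-connected component, denoted by $\core(B,Z)$, which meets every tall connected subgraph of $B-Z$.
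\end{lemma}

\begin{proof}
A \emph{bond} is a cut both of whose sides are connected.

\begin{claim}\label{cl:bond}
If a bond of $B$ has at most one edge outside $Z$, then exactly one of its sides is tall.
\end{claim}

\begin{proof}[Proof of Claim]
Let the bond have $j$ edges. They form a cycle in the plane dual of $B$. List them along this cycle, starting at the outer face if the cycle visits it. Consecutive edges then lie on a common unit square, so any $h$ consecutive edges meet at most four tiles.

Suppose that $j\ge w/4$. Then $j\ge h$, and the bond meets at most $4\lceil j/h\rceil\le8j/h$ tiles. Thus $R$ transversals cover at most $8Rj/h\le j/2$ of its edges. It follows that $j/2\le7g+1<w/8$, a contradiction.

Hence $j<w/4$, and some column of $B$ contains no edge of the bond. All rows containing no edge of the bond lie on the same side as this column. That side is tall, and the other side meets at most $j<w/4$ rows.
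\end{proof}

In $B$, contract each $2$-edge-connected component of $B-Z$ to a node. The bridges of $B-Z$ form a forest on these nodes. Extend it to a spanning tree $S$ of the contracted graph. Each edge of $S$ determines a bond of $B$ with at most one edge outside $Z$. Using Claim~\ref{cl:bond}, orient the edge towards the tall side. Let $H$ be a node at which all edges point inwards.

Every component of $S-H$ corresponds to a connected subgraph of $B$ that is adjacent to $H$ and is not tall. A connected subgraph of $B-Z$ avoiding $H$ lies in one of these subgraphs, so it is not tall either. Finally, a vertex in the first row lies in $H$ or in one of these subgraphs. Hence $H$ meets a row of index less than $w/4+1$. By symmetry, it meets a row of index greater than $3w/4$. Being connected, $H$ is tall.
\end{proof}

\begin{definition}
A restriction $\alpha$ is \emph{viable} if $V(\alpha)$ is tall. A clause is \emph{live} under $\alpha$ if some viable extension of $\alpha$ falsifies it. For $Z$ sparse in $B$, the restriction $\alpha$ \emph{fits} $(B,Z)$ if it is viable, assigns all edges of $G$ outside $B-Z$, and assigns no edge of $\core(B,Z)$.
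\end{definition}

Subrestrictions of viable restrictions are viable. A clause that is not live under $\alpha$ is not live under any extension of $\alpha$.

\begin{lemma}\label{lem:extend}
Let $\alpha$ fit $(B,Z)$, let $B'\subseteq B$ be a box, and let $Z'\supseteq Z$ be sparse in $B'$. Let $Q$ consist of $\dom\alpha$, all edges outside $B'-Z'$, and possibly all variables of a clause that has, under $\alpha$, a basis contained in $Z'$.
\begin{enumerate}
\item[(a)] Every viable extension of $\alpha$ with domain $Q$ fits $(B',Z')$.
\item[(b)] For every vertex $v$ of $\core(B',Z')$, the restriction $\alpha$ extends to some $x\in A_v$, and $x|_Q$ is viable for every such $x$.
\end{enumerate}
\end{lemma}

\begin{proof}
The graph $H'=\core(B',Z')$ is a tall $2$-edge-connected subgraph of $B-Z$. By Lemma~\ref{lem:core}, it is contained in $\core(B,Z)$. So it has no edge in $\dom\alpha\cup Z'$. If $Y\subseteq Z'$ is a basis of a clause, then the other free variables of that clause are bridges of $G-\dom\alpha-Y$, and hence are not edges of $H'$. Thus $Q$ contains no edge of $H'$, which proves (a).

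By Fact~\ref{fact:parity}, the set $V(\alpha)$ is the vertex set of a component of $G-\dom\alpha$. This component is a tall connected subgraph of $B-Z$, so it meets $\core(B,Z)$. As no edge of the core is assigned, the component contains the core, and in particular $v$. This gives $x$. By the same fact, $V(x|_Q)$ is the vertex set of the component of $G-Q$ containing $v$. That component contains $H'$ and is therefore tall.
\end{proof}

\subsection{Halving a Box}

The following notion takes the place of a window.

\begin{definition}
Let $0\le r\le R$. A \emph{stage of age $r$} is a tuple $(B,Z,\rho,[s,t])$ such that
\begin{enumerate}
\item $Z\cap E(B)$ is covered by $r$ transversals of size at most $m$ and at most $3g$ further edges,
\item $\rho$ fits $(B,Z)$, and
\item $0\le s\le t\le T$, no clause of $\cC_s$ is live under $\rho$, and $\rho$ falsifies a clause of $\cC_t$.
\end{enumerate}
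\end{definition}

\begin{lemma}\label{lem:interior}
Every stage satisfies $t\ge s+2$.
\end{lemma}

\begin{proof}
The falsified clause $C\in\cC_t$ is live under $\rho$, so $C\notin\cC_s$. It is not an axiom, because falsifying an axiom at $v$ would force $V(\rho)\subseteq\{v\}$. Suppose that $C$ is the resolvent of two clauses of $\cC_s$ on the edge $e$. By Lemma~\ref{lem:extend} with $Z'=Z\cup\{e\}$, some viable extension of $\rho$ assigns $e$. It falsifies one of the two clauses, which is then live under $\rho$. This is a contradiction.
\end{proof}

\begin{lemma}[Halving lemma]\label{lem:halving}
Let $(B,Z,\rho,[s,t])$ be a stage of age $r<R$ in which $B$ has $2\ell'$ columns, where $\ell'\ge w$. Then there is a stage $(B',Z',\rho',[a,b])$ of age $r+1$ such that $B'$ has $\ell'$ columns, $\rho'$ extends $\rho$, and $[a,b]\subseteq[s,t]$. Moreover, whenever $a<u<b$, more than $g$ clauses of $\cC_u$ are live under $\rho$ but not under $\rho'$.
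\end{lemma}

\begin{proof}
Call a clause \emph{narrow} if, under $\rho$, it is live and has rank at most $2g$. Call a time $u\in[s,t]$ \emph{good} if there is a restriction $\sigma$ with $|\sigma|\le g$ such that $\rho\sigma$ is viable and satisfies all narrow clauses of $\cC_u$. The time $s$ is good and $t$ is not. Let $a$ be the last good time, with witness $\sigma$. By Lemma~\ref{lem:extend}(a), the restriction $\rho\sigma$ fits $(B,Z\cup\dom\sigma)$.

\begin{claim}\label{cl:clear}
There are a transversal $J$ with $|J|\le m$ and an extension $\rho_1$ of $\rho\sigma$ such that no clause of $\cC_a$ is live under $\rho_1$, and $\rho_1$ fits $(B,Z_1)$ for $Z_1=Z\cup\dom\sigma\cup J$.
\end{claim}

\begin{proof}[Proof of Claim]
Form a transversal $P$ by picking a uniformly random edge from each non-empty tile, independently. The set $Z\cup\dom\sigma\cup P$ is sparse in $B$. Choose a vertex $v$ of its core, and then a uniformly random $x\in A_v$ extending $\rho\sigma$. By Lemma~\ref{lem:extend}(b), this is possible, and the restriction of $x$ to $\dom(\rho\sigma)\cup P$ is viable.

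Let $C\in\cC_a$ be live under $\rho\sigma$. It is not narrow, so its rank exceeds $2g$ under $\rho$ and exceeds $g$ under $\rho\sigma$. Fix a set $I$ of $g$ variables of $C$ that is independent under $\rho\sigma$. Conditioned on $P$, the values $x|_I$ are uniform by Fact~\ref{fact:parity}(b). The probability that $x|_{I\cap P}$ does not satisfy $C$ is therefore
\[
\mathbb{E}\big[2^{-|I\cap P|}\big]=\prod_{U}\Big(1-\frac{|I\cap U|}{2|U|}\Big)\le e^{-g/(4h^2)}\le e^{-k}<\frac1m,
\]
where $U$ ranges over the non-empty tiles.

Fix an outcome for which all these clauses are satisfied. Let $J\subseteq P$ consist of one satisfying edge for each of them, and let $\rho_1$ be the restriction of $x$ to $\dom(\rho\sigma)\cup J$. It is viable, so it fits $(B,Z_1)$ by Lemma~\ref{lem:extend}(a).
\end{proof}

Let $b$ be the first time after $a$ at which $\cC_b$ contains a clause $C^*$ that, under $\rho_1$, is live and has rank at most $2g$. The falsified clause of $\cC_t$ shows that $b\le t$.

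\begin{claim}\label{cl:gain}
If $a<u<b$, then $\cC_u$ contains more than $g$ narrow clauses, and none of them is live under $\rho_1$.
\end{claim}

\begin{proof}[Proof of Claim]
Narrow clauses have rank at most $2g$ under every extension of $\rho$. So the second assertion follows from the choice of $b$.

Suppose that $\cC_u$ has at most $g$ narrow clauses. We treat them one by one and build a restriction $\sigma'$, adding at most one value per clause and keeping $\rho_1\sigma'$ viable. By Lemma~\ref{lem:extend}(a), the restriction $\rho_1\sigma'$ then fits $(B,Z_1\cup\dom\sigma')$.

Let $C$ be the next narrow clause and let $Y$ be a basis of $C$ under $\rho_1\sigma'$. Within $B$, the set $Z_1\cup\dom\sigma'\cup Y$ is covered by $r+1\le R$ transversals and $3g+g+g+2g=7g$ further edges. By Lemma~\ref{lem:extend}(b), some viable extension of $\rho_1\sigma'$ assigns all variables of $C$. Since $C$ is not live under $\rho_1$, this extension satisfies $C$. Add one of its values that satisfies $C$ to $\sigma'$.

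At the end, $|\sigma'|\le g$, and $\rho\sigma'$ is viable and satisfies all narrow clauses of $\cC_u$. So $u$ is good, contrary to the choice of $a$.
\end{proof}

Extend $\rho_1$ to $\rho_2$ by falsifying the free literals of $C^*$. As $C^*$ is live under $\rho_1$, the restriction $\rho_2$ is viable. Let $Y^*$ be a basis of $C^*$ under $\rho_1$ and put $Z'=Z_1\cup Y^*$. Within $B$, the set $Z'$ is covered by $r+1$ transversals of size at most $m$ and $3g+g+2g=6g$ further edges. By Lemma~\ref{lem:extend}(a), the restriction $\rho_2$ fits $(B,Z')$.

Split $B$ into two boxes with $\ell'$ columns each. One of them, say $B'$, contains at most $3g$ of the further edges. By Lemma~\ref{lem:extend}, some extension $\rho'$ of $\rho_2$ fits $(B',Z')$. It falsifies $C^*\in\cC_b$, so $(B',Z',\rho',[a,b])$ is a stage of age $r+1$ by Claim~\ref{cl:clear}. The last assertion of the lemma follows from Claim~\ref{cl:gain}.
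\end{proof}

\subsection{Counting the Rounds}

\begin{proof}[Proof of Lemma~\ref{lem:grid}]
Let $q=\lfloor\log(\ell/w)\rfloor\ge1$ and let $B$ be a box with $2^qw$ columns. Choose $v\in V(B)$ and $x\in A_v$, and let $\rho$ be the restriction of $x$ to the edges outside $B$. Then $(B,\emptyset,\rho,[0,T])$ is a stage of age $0$.

We pass from stage to stage, always extending the restriction and never enlarging the interval. Suppose that Lemma~\ref{lem:halving} is applied $n\ge1$ times in the process. By Lemma~\ref{lem:interior}, some time $u$ lies in the interior of the last interval, and hence of all of them. In each application, more than $g$ clauses of $\cC_u$ cease to be live. No clause becomes live again, so
\begin{equation}\label{eq:count}
m>ng.
\end{equation}
At least one application is possible, which gives $m>g\ge R$.

Lemma~\ref{lem:halving} does not apply to a stage of age $R$, so we reset the age as follows. Put $j=2k+2$. In a stage of age $R$, the box contains at most $Rm+3g\le4m^2<2^j$ edges of $Z$. If it has at least $2^jw$ columns, split it into $2^j$ boxes of equal length. One of them, say $B'$, contains no edge of $Z$. By Lemma~\ref{lem:extend}, we can extend the restriction to fit $(B',Z)$. This gives a stage of age $0$ with the same interval.

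Each application of Lemma~\ref{lem:halving} divides the number of columns by $2$, and each reset divides it by $2^j$. Thus $n$ applications are possible whenever $n+j\lfloor(n-1)/R\rfloor\le q$. The largest such $n$ satisfies $n+j\lfloor n/R\rfloor\ge q$. By \eqref{eq:count},
\[
m>\frac{gq}{1+j/R}.
\]
Since $g=\Omega(w)$, $q\ge\frac12\log(\ell/w)$, and $j/R=O\big(\sqrt{(\log m)^3/w}\big)$, the lemma follows for sufficiently small $c$.
\end{proof}

\section{Conclusion}

Clause space can be exponential in variable space, even for $4$-CNF formulas. For Tseitin formulas on a wide range of grids and on highly connected graphs, and for all formulas substituted with long enough parities, clause space equals depth up to a constant factor. On these formulas, a decision tree already makes essentially optimal use of memory.

Three questions remain. First, we do not determine the clause space of Tseitin formulas on arbitrary graphs. The parity of a small cut can be stored explicitly, so a general characterisation has to treat small and large cuts differently. Second, Theorem~\ref{thm:lifting} assumes $w=\Omega(\log^2d)$, whereas we only know that $w=\Omega(\log d)$ is necessary. Third, does Theorem~\ref{thm:lifting} hold for monomial space in polynomial calculus? Theorem~\ref{thm:grid} does not carry over in characteristic two, where the equations can be summed in a single sweep while storing $O(w)$ monomials.

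\end{document}
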